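\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,textwidth=6.1in,textheight=8.8in,centering]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\mathfrak h}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}

\title[Cyclic Higgs bundles and the TBA]{Cyclic Higgs Bundles, Steinberg Frames, and the Thermodynamic Bethe Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

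\begin{document}

\begin{abstract}
We prove that the Stokes data of polynomial cyclic Higgs bundles on the plane solve the thermodynamic Bethe ansatz (TBA) equations predicted by Gaiotto--Moore--Neitzke, by Alday--Maldacena--Sever--Vieira, and by the ODE/IM correspondence. The result holds in every ADE type, in every degree, and for every value $R\ge0$ of the coupling, on an open set of polynomials containing all those with simple real zeros. The value $R=0$ is the case of opers. The main step is the absence of zeros of the $T$-functions in the physical strip. We realize these functions as principal minors of a shifted monodromy in Steinberg form and estimate them along geodesics of a flat metric. The Pl\"ucker identity then prevents zeros from entering the strip as $R$ decreases from infinity. We conclude by proving that the regularized energy of the harmonic metric equals the TBA free energy up to an explicit constant.
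\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{From Stokes multipliers to integral equations}

The Stokes multipliers of a linear differential equation with polynomial coefficients are transcendental functions of those coefficients. Dorey and Tateo observed that for anharmonic oscillators they can be computed from the thermodynamic Bethe ansatz (TBA), a system of nonlinear integral equations from two-dimensional scattering theory \cite{DT}. Gaiotto, Moore, and Neitzke proposed integral equations of the same kind for the flat connections of Hitchin systems \cite{GMN1,GMN2}. Alday, Maldacena, Sever, and Vieira obtained such equations for minimal surfaces in anti-de Sitter space, together with a formula for the area \cite{AMSV}. These connections depend on a coupling $R>0$. In Gaiotto's conformal limit $R\to0$ they become opers \cite{Ga}. Dumas and Neitzke call the resulting prediction the \emph{twistor Riemann--Hilbert conjecture} and test it numerically for $SL_2$ and $SL_3$ \cite{DN}. It asserts that the nonabelian Hodge correspondence can be computed without solving a partial differential equation.

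A derivation of the TBA equations needs three facts about certain entire functions built from the Stokes data, the \emph{$T$-functions}. They must satisfy functional relations, have prescribed asymptotics in a strip, and have no zeros in that strip. The third fact is usually assumed. It does not follow from the other two, which are shared by the solutions describing excited states. For $R$ large one can hope to deduce it from WKB estimates, but for moderate $R$, and for opers, there is no small parameter.

We prove the absence of zeros for all $R\ge0$ and all ADE groups, for cyclic Higgs bundles defined by polynomials whose zeros are close to being aligned. This establishes the conjecture on an open part of the chamber known as the minimal chamber. In the rest of that chamber we obtain it only for large $R$, and we do not treat the other chambers.

\subsection{Cyclic Higgs bundles and shifted monodromy}

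Let $G$ be a simply connected simple complex group of type $A$, $D$, or $E$, with Lie algebra $\g$, rank $r$, and Coxeter number $h$. The simple roots are $\alpha_a$, $a\in I$, and $\alpha_0$ is the lowest root. We put $\widehat I=I\cup\{0\}$ and define the marks by $\sum_{\widehat I}n_a\alpha_a=0$ and $n_0=1$. The Chevalley generators $e_a,f_a$, $a\in\widehat I$, are normalized in Section~\ref{sec:lie}. The Dynkin diagram has adjacency matrix $B$ and a bipartition $I=I_0\sqcup I_1$, with $\epsilon_a\in\{0,1\}$ the color of $a$. The \emph{masses} $m_a>0$ are defined by
\[
 Bm=2\cos(\pi/h)\,m,\qquad \sum_{a\in I}m_a^2=2h .
\]

A polynomial $p$ of degree $d\ge2$ defines the cyclic Higgs field $(f+pf_0)\,dz$ on $\C$, where $f=\sum_{a\in I}\sqrt{n_a}\,f_a$. For $R>0$, Hitchin's equation becomes the affine Toda equation
\begin{equation}\label{eq:toda}
 \partial_z\partial_{\bar z}u
 =R^2\Bigl(\sum_{a\in I}n_ae^{\alpha_a(u)}\alpha_a^\vee
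   +|p|^2e^{\alpha_0(u)}\alpha_0^\vee\Bigr)
\end{equation}
for a function $u$ with values in the real Cartan subspace $\gh_\R$. It has a unique solution on $\C$. For $R=0$ we put $u=0$. The connections
\begin{equation}\label{eq:connection}
\begin{split}
 \nabla_t=d&+(f+tpf_0-\partial_zu)\,dz\\
 &+R^2\Bigl(\sum_{a\in I}\sqrt{n_a}\,e^{\alpha_a(u)}e_a
      +t^{-1}\bar p\,e^{\alpha_0(u)}e_0\Bigr)d\bar z,
 \qquad t=e^{h\vartheta},
\end{split}
\end{equation}
are flat. Up to a constant gauge, they form the twistor family of the Higgs bundle, with parameter $\zeta=Re^{-\vartheta}$. At $R=0$ they are the opers $\partial_z+f+tpf_0$. For $SL_N$ these are equivalent to the scalar equations $y^{(N)}=\mathrm{const}\cdot tp\,y$.

Prescribed asymptotics in a sector at infinity select a $G$-valued flat frame $\Y(\vartheta)$, entire in $\vartheta$ (Proposition~\ref{prop:frames}). The shift $\vartheta\mapsto\vartheta+2\pi i/h$ leaves the connection unchanged and moves the sector. The Stokes data are therefore encoded by the \emph{shifted monodromy}
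\[
 \mathcal M(\vartheta)=\Y(\vartheta+2\pi i/h)^{-1}\Y(\vartheta)\in G .
\]
With $\Delta_a$ the principal minor in the fundamental representation $V_a$, the $T$-functions are
\begin{equation}\label{eq:T}
 T_{a,k}(\theta)=\Delta_a\bigl(\Y(\theta_a+i\pi k/h)^{-1}\Y(\theta_a-i\pi k/h)\bigr),
 \qquad \theta_a:=\theta-\frac{i\pi}2-\frac{i\pi\epsilon_a}h,
\end{equation}
for integers $k\ge0$. The element $\mathcal M$ lies in Steinberg's cross-section, and its coordinates there are shifts of the functions $T_{a,1}$. These $r$ functions thus determine all the Stokes data.

\subsection{Chains and the TBA equations}

Suppose that the zeros of $p$ are simple. The metric $|p|^{2/h}|dz|^2$ is complete and flat, with cone angle $2\pi+2\pi/h$ at each zero. Any two points are joined by a unique geodesic.

\begin{definition}\label{def:chain}
The polynomial $p$ is a \emph{chain} if its zeros can be numbered $z_1,\dots,z_d$ so that the geodesic segments $\Sigma_k=[z_k,z_{k+1}]$ contain no further zeros, and both angles between $\Sigma_{k-1}$ and $\Sigma_k$ exceed $\pi$ for $1<k<d$.
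\end{definition}

We add the rays $\Sigma_0$ from $z_1$ and $\Sigma_d$ from $z_d$ that make equal angles on both sides with the adjacent segments. The union $\mathcal L$ of $\Sigma_0,\dots,\Sigma_d$ is a geodesic line, which we orient from $\Sigma_d$ to $\Sigma_0$. The angle on its left at $z_k$ is $\pi+\pi/h+\chi_k$. The \emph{bending angles} $\chi_k$ satisfy $|\chi_k|<\pi/h$ and $\chi_1=\chi_d=0$. We write $\ell_k$ for the length of $\Sigma_k$, $1\le k<d$. We also fix a branch of $\log p$ on $\Sigma_0$ and an argument $\varphi_0$ of $p^{1/h}dz$ along $\Sigma_0$, and put $\varphi_k=\varphi_{k-1}+\chi_k$.

Every quadratic polynomial with distinct zeros is a chain with all $\chi_k=0$. So is every polynomial with simple real zeros, for which $\mathcal L=\R$ and $\ell_k=\int_{z_{k+1}}^{z_k}|p|^{1/h}dz$. Being a chain with small bending angles is an open condition on $p$.

The \emph{$Y$-functions} are
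\[
 Y_{a,k}(\theta)=\frac{T_{a,k-1}\,T_{a,k+1}}{\prod_{b\sim a}T_{b,k}}(\theta-i\varphi_k),
 \qquad a\in I,\quad 1\le k<d,
\]
where $b\sim a$ means $B_{ab}=1$. For $SL_2$ they are cross-ratios of subdominant solutions. We put $L_{a,k}=\Log(1+Y_{a,k})$, with the principal branch, and $L_{a,0}=L_{a,d}=0$. The integer matrices $U_0=1$, $U_1=B$, $U_{n+1}=BU_n-U_{n-1}$ define the kernel
\begin{equation}\label{eq:kernel}
 K(\theta)=\frac1{2\pi}\sum_{n=1}^{h-1}U_{n-1}\,
   \frac{\sin(\pi n/h)}{\cosh\theta-\cos(\pi n/h)} .
\end{equation}
Equivalently, $4\pi iK$ is a sum, with integer coefficients, of the Cauchy kernels $\coth\frac12(\theta\pm i\pi n/h)$ used in \cite{GMN1}. With convolution over $\R$, the TBA equations are
\begin{equation}\label{eq:TBA}
\begin{split}
 \log Y_{a,k}(\theta)={}&-m_a\ell_k\bigl(e^\theta+R^2e^{-\theta}\bigr)
   -\sum_b\bigl((BK)_{ab}*L_{b,k}\bigr)(\theta)\\
 &+\sum_b\Bigl[(K_{ab}*L_{b,k-1})(\theta-i\chi_k)
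              +(K_{ab}*L_{b,k+1})(\theta+i\chi_{k+1})\Bigr].
\end{split}
\end{equation}

\begin{theorem}\label{thm:main}
There is a number $\chi_*>0$, depending only on $G$ and $d$, such that the following statements hold for every chain of degree $d$ with $\max_k|\chi_k|\le\chi_*$ and every $R\ge0$.
\begin{enumerate}[label=(\roman*)]
\item For $1\le k<d$, the function $T_{a,k}$ has no zeros in the strip $|\im\theta+\varphi_k|\le\pi/h$.
\item On the real line the functions $Y_{a,k}$ are bounded, avoid $(-\infty,-1]$, and solve \eqref{eq:TBA}. They determine the Stokes data by
\[
 T_{a,1}(\theta-i\varphi_1)=\exp\sum_b(K_{ab}*L_{b,1})(\theta),
 \qquad |\im\theta|<\pi/h .
\]
\item This solution is obtained by iterating the explicit contraction \eqref{eq:Theta}. If all $\chi_k$ vanish, it is the unique bounded positive continuous solution of \eqref{eq:TBA}.
\end{enumerate}
For an arbitrary chain, statements (i) and (ii) hold for all sufficiently large $R$.
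\end{theorem}

For $SL_2$ one has $K=1/(2\pi\cosh\theta)$, and \eqref{eq:TBA} is the system of \cite{AMSV} for $R>0$ and of \cite{IMS} for $R=0$. For $SL_N$ and $R=0$ it is the system proposed in \cite{IKKS,IKS}. For $d=2$ it is the TBA of the ADE scattering theories \cite{KM,Za}. For example, the Stokes data of the $E_8$ Higgs bundle with $p=z^2-1$ are given by the TBA of the Ising model in a magnetic field. For general $G$ and $d$, the equations are those of the scattering theories in \cite{FK}, with imaginary resonance parameters.

\subsection{The regularized energy}

For $R>0$, the energy of the harmonic metric, with the contribution of the flat metric subtracted, is
\[
 \mathcal E=R^2\int_\C\Bigl(\sum_{a\in I}n_ae^{\alpha_a(u)}
   +|p|^2e^{\alpha_0(u)}-h|p|^{2/h}\Bigr)\,d^2z ,
\]
where $d^2z$ is Lebesgue measure.

\begin{theorem}\label{thm:energy}
If $R>0$, then in each case covered by Theorem~\ref{thm:main},
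\[
 \mathcal E=\frac{\pi rd}{24}
 +\frac h{4\pi}\sum_{a\in I}\sum_{k=1}^{d-1}m_a\ell_k\int_\R e^\theta L_{a,k}(\theta)\,d\theta .
\]
\end{theorem}

For $SL_2$ this is the area formula of \cite{AMSV} for minimal surfaces in $AdS_3$.

\subsection{Relation to previous work}

Our starting point is Zeitlin's treatment of the ODE/IM correspondence \cite{Ze}. There, the sectorial solutions in all fundamental representations are assembled into one $G$-valued frame. Contraction in two directions puts its shifted monodromy in Steinberg form, and the Pl\"ucker identity gives functional relations among generalized minors. That paper concerns holomorphic families and $q$-opers and does not consider zeros of $T$-functions or integral equations. We use the same mechanism for the nonholomorphic connections \eqref{eq:connection}, so we give the proofs again in this setting. Steinberg's cross-section also describes the Stokes data in \cite{GH,HJ}. The $T$-system for minors of products of its elements appears in the work of Francone and Leclerc \cite{FL}. The use of the Perron eigenvector to select subdominant solutions is due to Masoero, Raimondo, and Valeri \cite{MRV}.

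In rank one and at $R=0$, the location of the zeros is known for special potentials from reality theorems for their spectra \cite{DDT,Sh}. The cubic oscillator is studied in \cite{Ma}, and Allegretti constructs meromorphic solutions of the rank-one Riemann--Hilbert problem \cite{Al}. For higher-order equations, \cite{IKKS,IKS} rely on assumptions about analyticity and on numerical tests. The massive correspondence was introduced in \cite{LZ}, and its formulation for harmonic maps in \cite{Ne}. We know of no published proof of the TBA equations for Stokes data in rank greater than one.

Several of our tools have earlier counterparts. Hilfiker and Runkel proved existence and uniqueness for real TBA systems by a contraction in a norm weighted by Perron eigenvectors \cite{HR}. Section~\ref{sec:contraction} uses that idea for a different form of the equations. The estimates for \eqref{eq:toda} are of the kind found in \cite{DW,LM,Mo}, and the conformal limit on compact surfaces is proved in \cite{DFKMMN}. The computation of the energy by a bilinear identity follows \cite{AM,AMSV}. The new ingredients are an estimate of the minors along normal geodesics that is uniform in $R\ge0$, and the continuation in $R$ that excludes zeros.

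\subsection{Organization of the paper}

Section~\ref{sec:setup} contains the Lie-theoretic conventions and the estimates for the Toda equation. Section~\ref{sec:frames} constructs the sectorial frames and derives the Steinberg form and the $T$-system. Section~\ref{sec:geodesics} estimates the $T$-functions of a chain. Theorem~\ref{thm:main} is proved in Section~\ref{sec:TBA}, and Theorem~\ref{thm:energy} in Section~\ref{sec:energy}.

\section{Lie-theoretic setup and the Toda equation}\label{sec:setup}

In this section we diagonalize the cyclic element and then estimate the solution of \eqref{eq:toda} uniformly in $R$.

\subsection{The cyclic element}\label{sec:lie}

We fix a maximal torus $H$, opposite unipotent subgroups $N_\pm$, and a compact real form with adjoint $*$, so that $e_a=f_a^*$ and $[e_a,f_b]=\delta_{ab}\alpha_a^\vee$ for $a,b\in\widehat I$. This determines $f_0$ up to a phase. The invariant form satisfies $(e_a,f_b)=\delta_{ab}$, and $\rho$ is the half-sum of the positive coroots. Representations carry Hermitian norms invariant under the compact form. In $V_a$, the unit vector $v_a$ has highest weight $\omega_a$, the covector $v_a^*$ is dual to it, and $\Delta_a(g)=v_a^*gv_a$.

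Let $\dot s_a$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the simple-root subgroup at $a$. We put $c_\epsilon=\prod_{a\in I_\epsilon}s_a$ and
\[
 c=c_1c_0,\qquad \dot c=\prod_{a\in I_1}\dot s_a\prod_{a\in I_0}\dot s_a,
 \qquad \Lambda=f+f_0 .
\]
The relation among the marks gives $[\Lambda^*,\Lambda]=0$. We also put
\[
 \nu_a=\frac{m_a}{2\sin(\pi/h)},\qquad
 D=\sum_{a\in I}\nu_ae^{i\pi\epsilon_a/h}\alpha_a^\vee,\qquad
 H_\psi=\re(e^{i\psi}D)\in\gh_\R .
\]

\begin{proposition}\label{prop:kostant}
The element $D$ is regular, $cD=e^{2\pi i/h}D$, and $c$ has no fixed vector in $\gh$. For a suitable phase of $f_0$, there is a unitary $g_0\in G$ with
\[
 \Ad(g_0^{-1})\Lambda=D,\qquad \Ad(g_0^{-1})\Lambda^*=\overline D,\qquad
 g_0^{-1}e^{-2\pi i\rho/h}g_0=\dot c .
\]
\end{proposition}

\begin{proof}
This is Kostant's theorem \cite{Ko}. In \cite[Section~2]{Ze} it is given in the following form: for a suitable highest-root vector $v$, one element of $G$ conjugates $\sum_If_a+v$ to a positive multiple of $D$ and $e^{-2\pi i\rho/h}$ to $\dot c$. A torus conjugation and a positive rescaling replace this cyclic element by $\Lambda$.

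The resulting $g_0$ intertwines two normal elements and two unitary elements. Hence $g_0^*g_0$ commutes with $D$ and with $\dot c$. It is a positive element of $H$ fixed by $c$, so it equals $1$. Finally, $(\Lambda,\Lambda^*)=h=\frac12\sum m_a^2=(D,\overline D)$ shows that the positive multiple is $1$.
\end{proof}

We write $\gh_\Lambda$ for the centralizer of $\Lambda$. Conjugation by $e^{2\pi i\rho/h}$ fixes $\gh$ and has no fixed vector in $\gh_\Lambda$. Thus $\gh$ lies in $\gh_\Lambda^\perp$, on which $\operatorname{ad}\Lambda$ is invertible.

\begin{lemma}\label{lem:dominance}
The element $H_\psi$ is strictly dominant for $-\pi/h<\psi<0$. If
\[
 \psi\in J_a:=[-\pi/h,\pi/h]-\pi\epsilon_a/h,
\]
then $\omega_a(H_\psi)\ge\mu(H_\psi)$ for every weight $\mu$ of $V_a$.
\end{lemma}

\begin{proof}
One computes $\alpha_b(H_\psi)=m_b\sin(\psi+\pi/h)$ for $b\in I_0$ and $\alpha_b(H_\psi)=-m_b\sin\psi$ for $b\in I_1$. This proves the first assertion, and the second for $\psi\in[-\pi/h,0]$. Since $c_1D=\overline D$, we have $H_\psi=c_1H_{-\psi}=c_0H_{-\psi-2\pi/h}$. The element $c_{1-\epsilon_a}$ fixes $\omega_a$, which gives the other half of $J_a$.
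\end{proof}

We use two further facts. The first is the parametrization of Steinberg's cross-section \cite{St},
\begin{equation}\label{eq:section}
 (N_+\cap\dot cN_-\dot c^{-1})\,\dot c
 =\Bigl\{\prod_{a\in I_1}e^{q_ae_a}\dot s_a\prod_{a\in I_0}e^{q_ae_a}\dot s_a:\ q\in\C^I\Bigr\},
\end{equation}
in which $q_a$ is the value of $\Delta_a$. The second is the Pl\"ucker identity \cite[Theorem~1.17]{FZ}. If $(g_{jl})$ is the $2\times2$ block of $g\in G$ on the weight vectors $v_a,f_av_a$, then
\begin{equation}\label{eq:plucker}
 g_{11}g_{22}-g_{12}g_{21}=\prod_{b\sim a}\Delta_b(g).
\end{equation}

\subsection{The harmonic metric}

A \emph{flat coordinate} is a local primitive $w$ of a branch of $p^{1/h}dz$, together with a branch of $\log w'$. We write $\delta(z)$ for the flat distance to the zeros of $p$. The function $x=u-\frac2h\log|p|\,\rho$ satisfies
\begin{equation}\label{eq:toda-flat}
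 \partial_w\partial_{\bar w}x=R^2\sum_{a\in\widehat I}n_ae^{\alpha_a(x)}\alpha_a^\vee .
\end{equation}
Derivatives of $x$ are always taken in flat coordinates.

\begin{proposition}\label{prop:toda}
For $R>0$, equation \eqref{eq:toda} has a unique smooth solution on $\C$, and $x$ and its derivatives decay exponentially as $\delta\to\infty$. The functions $\nabla u$, $\nabla^2u$, and $R^2e^{\alpha_a(u)}$, $a\in\widehat I$, depend continuously on $R\in[0,\infty)$, locally uniformly in $z$. For each $\delta_0>0$ there is a constant $C$, independent of $R\ge0$, such that
\begin{equation}\label{eq:toda-estimate}
 \delta(1+R\delta)|\nabla x|+\delta^2|\nabla^2x|
 +R^2\delta^2\max_{a\in\widehat I}\bigl|e^{\alpha_a(x)}-1\bigr|\le C
 \qquad(\delta\ge\delta_0).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Interior estimate.}
Since $\sum n_a\alpha_a=0$, the largest $\alpha_a(x)$ is at least a fixed positive multiple of $|x|$. Hence any solution of \eqref{eq:toda-flat} satisfies
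\[
 \partial_w\partial_{\bar w}|x|^2
 \ge2R^2\sum_an_a\alpha_a(x)\bigl(e^{\alpha_a(x)}-1\bigr)
 \ge C^{-1}R^2\bigl(|x|^2+|x|^4\bigr).
\]
On a flat disc $|w|<\varrho$, comparison with Osserman's supersolution $C\varrho^2R^{-2}(\varrho^2-|w|^2)^{-2}$ gives $|x(0)|^2\le C(R\varrho)^{-2}$, whatever the boundary values are. Thus $x$ is bounded where $R\delta$ is bounded below. The linear term in the differential inequality and interior elliptic estimates now give, for each $b>0$ and some $c'>0$,
\begin{equation}\label{eq:decay}
 |\nabla^jx|\le C_{b,j}R^je^{-c'R\delta}\qquad(R\delta\ge b).
\end{equation}

\emph{Existence and uniqueness.}
The right side of \eqref{eq:toda} is the gradient of a convex function of $u$. For two solutions, $|u-u'|^2$ is therefore subharmonic. It tends to zero at infinity by \eqref{eq:decay}, so $u=u'$.

On a disc $|z|<N$, minimizing the associated convex functional gives a smooth solution with zero boundary values. On a fixed circle surrounding the zeros, the interior estimate bounds these solutions independently of $N$. Inside the circle, convexity and Kato's inequality give $\Delta|u|\ge-C$, so they are bounded there as well. A subsequence converges to a solution on $\C$.

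These bounds are locally uniform in $R>0$ and in the polynomial $p$ of degree $d$, even when zeros collide. By uniqueness, $u$ depends continuously on $(p,R)$ in $C^\infty_{\mathrm{loc}}$.

\emph{Small $R$.}
Put $\kappa=h/(h+d)$ and $p_R(z)=R^{\kappa d}p(R^{-\kappa}z)$. Direct substitution gives
\begin{equation}\label{eq:scaling}
 u(z)=\tilde u_R(R^\kappa z)+2(\kappa-1)\log R\cdot\rho,
\end{equation}
where $\tilde u_R$ is the solution for $p_R$ with coupling $1$. As $R\to0$, the polynomial $p_R$ tends to the leading monomial of $p$. Hence $\tilde u_R$ is bounded in $C^\infty_{\mathrm{loc}}$ for $R\le1$, and \eqref{eq:scaling} gives continuity at $R=0$.

Estimate \eqref{eq:decay} implies \eqref{eq:toda-estimate} if $R\ge1$ or $R\delta\ge1$. In the remaining case, $\delta$ is comparable to $(1+|z|)|p|^{1/h}$ and to $(1+|z|)^{1/\kappa}$, so $R^\kappa(1+|z|)$ is bounded. By \eqref{eq:scaling}, the $z$-derivatives of $u$ of order $j=1,2$ are $O((1+|z|)^{-j})$. The functions $R^2e^{\alpha_a(u)}$, $a\in I$, and $R^2|p|^2e^{\alpha_0(u)}$ are $O((1+|z|)^{-2})$. In flat coordinates these bounds become $\nabla^jx=O(\delta^{-j})$ and $R^2e^{\alpha_a(x)}=O(\delta^{-2})$. The same bounds are immediate for $R=0$.
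\end{proof}

\section{Sectorial frames and the Steinberg form}\label{sec:frames}

In this section we construct the frame $\Y(\vartheta)$ from its highest-weight columns and the highest-weight rows of its inverse. We then compare consecutive frames. The polynomial is not yet required to be a chain.

\subsection{The WKB gauge}

In a flat coordinate we put
\[
 P_\vartheta=(e^\vartheta w')^\rho g_0,\qquad
 S_\vartheta=e^\vartheta wD+R^2e^{-\vartheta}\bar w\overline D .
\]
A ray or line is \emph{straight} if it is affine in $w$. Along a straight ray of direction $\xi$, parametrized by arc length $s$,
\begin{equation}\label{eq:rate}
 \re\frac{dS_\vartheta}{ds}
 =\bigl(e^{\re\vartheta}+R^2e^{-\re\vartheta}\bigr)H_{\xi+\im\vartheta}.
\end{equation}

\begin{lemma}\label{lem:gauge}
Put $\hbar=e^{-\vartheta}$. There is a $G$-valued frame $\widetilde P$, with $P_\vartheta^{-1}\widetilde P=1+O(|\hbar|/\delta)$, in which $\nabla_t=d+dS_\vartheta+E$ and
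\begin{equation}\label{eq:error}
 |E|\le C|\hbar|(1+R|\hbar|)\,\delta^{-2}
 \qquad\bigl(\delta\ge\max(\delta_0,|\hbar|)\bigr).
\end{equation}
Here $C$ depends only on $G$, $p$, and $\delta_0$. If $R>0$, there is a second frame $\widetilde P$, with $P_\vartheta^{-1}\widetilde P\to1$ as $\delta\to\infty$, in which \eqref{eq:error} holds with $\hbar=e^\vartheta/R^2$.
\end{lemma}

\begin{proof}
In the frame $(e^\vartheta w')^\rho$ the connection form is
\begin{equation}\label{eq:flat-form}
 (\hbar^{-1}\Lambda-\partial_wx)\,dw+\hbar R^2\Ad(e^x)\Lambda^*\,d\bar w .
\end{equation}
Let $X\in\gh_\Lambda^\perp$ solve $[\Lambda,X]=\partial_wx$, and take $\widetilde P=(e^\vartheta w')^\rho e^{\hbar X}g_0$. The element $\hbar X$ is $O(|\hbar|/\delta)$ by \eqref{eq:toda-estimate}. Conjugation by $e^{\hbar X}$ cancels the term $\partial_wx$. The remaining error is bounded by a constant times
\[
 |\hbar|\bigl(|\nabla x|^2+|\nabla^2x|+R^2|\Ad(e^x)\Lambda^*-\Lambda^*|\bigr)
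 +|\hbar|^2R^2|\nabla x| .
\]
Now \eqref{eq:toda-estimate} gives \eqref{eq:error}.

For $R>0$, the further gauge $e^x$ tends to $1$ at infinity and turns \eqref{eq:flat-form} into
\[
 (R^2e^{-\vartheta}\Lambda^*+\partial_{\bar w}x)\,d\bar w+e^\vartheta\Ad(e^{-x})\Lambda\,dw .
\]
This has the form \eqref{eq:flat-form} with $(w,\Lambda,x,\hbar)$ replaced by $(\bar w,\Lambda^*,-x,e^\vartheta/R^2)$. The same argument applies.
\end{proof}

\begin{lemma}\label{lem:volterra}
Consider a straight ray of direction $\xi$ on which $N(s)=\int_s^\infty|E|$ is finite. Let $v$ be a vector of weight $\mu$ in a representation, and suppose that $\mu(H_{\xi+\im\vartheta})$ is maximal among the weights. For a flat section $\Phi$, put $y=e^{\mu(S_\vartheta)}\widetilde P^{-1}\Phi$. Then
\[
 |y(s)|\le e^{N(s)}|y(s')|\qquad(s\le s').
\]
There is exactly one flat section with $y\to v$, and it satisfies $|y(s)-v|\le(e^{N(s)}-1)|v|$.
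\end{lemma}

\begin{proof}
For $s\le s'$ put $A=S_\vartheta(s')-S_\vartheta(s)$ and $W(s,s')=e^{A-\mu(A)}$. By \eqref{eq:rate}, this operator has norm at most one, and it fixes $v$. The flatness equation is equivalent to
\[
 y(s)=W(s,s')y(s')+\int_s^{s'}W(s,s'')\,E\,y(s'') .
\]
Gronwall's inequality gives the first estimate, and hence uniqueness. The Neumann series for
\begin{equation}\label{eq:volterra}
 y(s)=v+\int_s^\infty W(s,s'')\,E\,y(s'')
\end{equation}
gives existence and the second estimate.
\end{proof}

\subsection{The normalized frame}

Fix a flat coordinate $w$ and a branch of $\arg w$ on the universal cover of a neighborhood of infinity. For a chain, we take $w=\int_{z_1}^zp^{1/h}dz$ and $\arg w=\varphi_0$ on $\Sigma_0$. The function $w$ is asymptotic to a multiple of $z^{1+d/h}$. It therefore identifies the tail of any sector of finite opening with the tail of a sector on the Riemann surface of $\log w$, and $\delta\ge|w|/2$ there. A \emph{ray of direction $\xi$} on the cover is a straight ray along which $\arg w\to\xi$.

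\begin{proposition}\label{prop:frames}
There is a unique $G$-valued flat frame $\Y(\vartheta)$ of $\nabla_t$ such that
\[
 \mathcal F:=P_\vartheta^{-1}\Y(\vartheta)e^{S_\vartheta}\longrightarrow1
\]
uniformly on closed subsectors of $-\pi-\pi/h<\arg w+\im\vartheta<0$. It is entire in $\vartheta$ and continuous in $(\vartheta,R)\in\C\times[0,\infty)$. Along every ray of direction $\xi$,
\begin{equation}\label{eq:columns-rows}
 \mathcal Fv_a\to v_a\ \ \text{if }\xi+\im\vartheta\in J_a,
 \qquad
 v_a^*\mathcal F^{-1}\to v_a^*\ \ \text{if }\xi+\im\vartheta\in J_a-\pi .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Columns and rows.}
For a ray with $\xi+\im\vartheta\in J_a$, Lemmas~\ref{lem:dominance} and~\ref{lem:volterra} give a flat section $\Phi_a$ of $V_a$ with $y\to v_a$. We show that it does not depend on the ray.

Two parallel rays are joined far out by translates of a fixed segment, on which $\int|E|\to0$. The condition $y\to v_a$ therefore passes from one ray to the other. Now consider two nearby admissible directions. The ray of the second direction starting at the point $s$ of the first ray has $\int|E|=O(1/s)$. So the section defined by the second direction satisfies $y=v_a+O(1/s)$ along the first ray, and the two sections coincide. Since $J_a$ is connected, $\Phi_a$ is well defined.

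The dual representation gives in the same way a flat covector $\Phi_a^*$, normalized by $v_a^*$ along the rays with $\xi+\im\vartheta\in J_a-\pi$. On a fixed ray whose direction lies in the interior of the allowed interval, the Neumann series converges locally uniformly in $(\vartheta,R)$ by \eqref{eq:error}. Hence $\Phi_a$ and $\Phi_a^*$ are entire in $\vartheta$ and continuous in $(\vartheta,R)$.

\emph{The group element.}
Take $\xi+\im\vartheta\in(-\pi/h,0)$. In the sector $\xi-\pi<\arg w<\xi$, consider the straight line of direction $\xi$ at a large distance $\varrho$ from $w=0$. Its two ends normalize all the columns and all the rows, and $\int|E|=O(1/\varrho)$ on it. Along the whole line,
\begin{equation}\label{eq:line}
 e^{\omega_a(S_\vartheta)}P_\vartheta^{-1}\Phi_a=v_a+O(1/\varrho),\qquad
 e^{-\omega_a(S_\vartheta)}\Phi_a^*P_\vartheta=v_a^*+O(1/\varrho).
\end{equation}
The pairing $\Phi_a^*\Phi_a$ is constant, so it equals $1$.

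Let $g_s\in G$ be the value of $P_\vartheta e^{-S_\vartheta}$ at the point $s$ of this line, transported to a base point. By the first estimate of Lemma~\ref{lem:volterra}, $g_sv_a\to\Phi_a$ for all $a$ as $s\to+\infty$. The orbit of $(v_a)_a$ is closed in $\prod_a(V_a\setminus0)$, since it is the preimage of the flag variety in $\prod_a\mathbb P(V_a)$. Thus $\Phi_a=g_1v_a$ for one element $g_1\in G$. Similarly, $\Phi_a^*=v_a^*g_2^{-1}$.

All principal minors of $g_2^{-1}g_1$ equal $1$, so $g_2^{-1}g_1=n_-n_+$ with $n_\pm\in N_\pm$. The element $\Y=g_2n_-=g_1n_+^{-1}$ has $\Y v_a=\Phi_a$ and $v_a^*\Y^{-1}=\Phi_a^*$. This gives \eqref{eq:columns-rows}.

\emph{Asymptotics.}
The orbit map $g\mapsto(gv_a,v_a^*g^{-1})_a$ has stabilizer $N_+\cap N_-=\{1\}$, so it is an isomorphism onto its image. It follows that $\Y$ depends on $(\vartheta,R)$ as asserted, and that \eqref{eq:line} implies $\mathcal F=1+O(1/\varrho)$. Every distant point of a closed subsector in the statement lies on such a line with $\varrho$ comparable to $|w|$, for one of finitely many directions $\xi$. Hence $\mathcal F\to1$. Any frame with this limit has the same columns and rows, and so equals $\Y$.
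\end{proof}

\subsection{Shifted monodromy and the $T$-system}

The following proof is the contraction argument of \cite{Ze}.

\begin{proposition}\label{prop:steinberg}
The element $\mathcal M(\vartheta)$ lies in the cross-section \eqref{eq:section}, with coordinates $q_a=T_{a,1}\bigl(\vartheta+i\pi/2+i\pi(1+\epsilon_a)/h\bigr)$.
\end{proposition}

\begin{proof}
A prime denotes evaluation at $\vartheta+2\pi i/h$. Proposition~\ref{prop:kostant} gives $P'=P\dot c^{-1}$ and $S'=\Ad(\dot c)S$. For $n=\mathcal M\dot c^{-1}$ we obtain
\[
 e^{-S'}ne^{S'}=(\mathcal F')^{-1}\dot c\,\mathcal F\dot c^{-1}\longrightarrow1
\]
along the rays where both frames are normalized. These are the rays on which $\psi=\arg w+\im\vartheta+2\pi/h$ lies in $(-\pi+\pi/h,0)$. On such a ray $\re S'$ is a positive multiple of $|w|H_\psi$.

If $H_\psi$ is regular, the limit forces $n$ into the unipotent subgroup whose roots are positive on $H_\psi$. Indeed, $n$ lies in the corresponding Gauss cell, which is open and stable under conjugation by $H$. Its torus factor is not moved by the conjugation, and its negative root coordinates are expanded. Both must therefore be trivial.

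For $\psi\in(-\pi/h,0)$ this gives $n\in N_+$. For the direction $\psi-\pi+2\pi/h$, the Cartan element is $-cH_\psi$, which gives $n\in\dot cN_-\dot c^{-1}$. The formula for $q_a=\Delta_a(\mathcal M)$ is \eqref{eq:T} with $k=1$.
\end{proof}

\begin{proposition}\label{prop:Tsystem}
For $k\ge1$,
\begin{equation}\label{eq:Tsystem}
 T_{a,k}(\theta+i\pi/h)\,T_{a,k}(\theta-i\pi/h)
 =\prod_{b\sim a}T_{b,k}(\theta)+T_{a,k-1}(\theta)\,T_{a,k+1}(\theta).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\vartheta$ and put $\Y_{2j}=\Y(\vartheta+2\pi ij/h)$. The factorization \eqref{eq:section} allows us to insert frames $\Y_{2j+1}$ so that
\[
 \Y_{n+1}^{-1}\Y_n=\prod_{\epsilon_b\equiv n}e^{q_{b,n}e_b}\dot s_b ,
\]
where congruences are modulo $2$. We write $[n',n]_a=\Delta_a(\Y_{n'}^{-1}\Y_n)$. The subgroup $SL_2$ at a vertex $b\ne a$ fixes $v_a$ and $v_a^*$. Hence $[n',n]_a$ does not change when an index $j\not\equiv\epsilon_a$ is replaced by $j+1$. Comparison with \eqref{eq:T} gives
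\begin{equation}\label{eq:bracket}
 [n+2k,n]_a=T_{a,k}\bigl(\vartheta+i\pi/2+i\pi(n+k)/h\bigr)
 \qquad(n\equiv\epsilon_a).
\end{equation}

Now let $n\equiv\epsilon_a$ and $n'=n+2k$. On $v_a,f_av_a$, the inverse of $e^{qe_a}\dot s_a$ has matrix $\left(\begin{smallmatrix}0&1\\-1&q\end{smallmatrix}\right)$. Consequently the $2\times2$ block of $g=\Y_{n'+1}^{-1}\Y_n$ is
\[
 \begin{pmatrix}[n'+1,n]_a&-[n'+1,n+1]_a\\ [n',n]_a&-[n',n+1]_a\end{pmatrix}.
\]
By \eqref{eq:plucker} and the rule for changing indices,
\[
 [n'+2,n+2]_a\,[n',n]_a-[n'+2,n]_a\,[n',n+2]_a=\prod_{b\sim a}[n'+1,n+1]_b .
\]
By \eqref{eq:bracket}, this is \eqref{eq:Tsystem} at $\theta=\vartheta+i\pi/2+i\pi(n+k+1)/h$.
\end{proof}

\section{Generalized minors along normal geodesics}\label{sec:geodesics}

From now on $p$ is a chain. In this section we compute $T_{a,k}$ along a straight line that crosses $\Sigma_k$ orthogonally. The line avoids the zeros, so no analysis at turning points is needed.

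\subsection{The normal lines}

Let $\Pi^+$ and $\Pi^-$ be the left and right sides of $\mathcal L$. We continue $w$ from $\Sigma_0$ to both sides. By the definition of the bending angles, $dw$ has argument $\varphi_k\pm\pi k/h$ along $\Sigma_k$ on the side $\Pi^\pm$. Put
\[
 Z_k=\ell_ke^{i\varphi_k},\qquad
 b_k^\pm=-\sum_{j=1}^{k-1}e^{\pm i\pi j/h}Z_j,\qquad
 \beta_k=\sum_{j=1}^{k-1}Z_j\sin\frac{\pi(k-j)}h .
\]
For $k\ge1$, the number $b_k^\pm$ is the value of $w$ at $z_k$ from the side $\Pi^\pm$. The two functions
\begin{equation}\label{eq:wk}
 w_k=e^{\mp i\pi k/h}(w-b_k^\pm)\quad\text{on }\Pi^\pm,
 \qquad \log w_k'=\log w'\mp i\pi k/h,
\end{equation}
glue across $\Sigma_k$ to one flat coordinate. We let $\gamma_k$ be the straight line orthogonal to $\Sigma_k$, oriented from $\Pi^-$ to $\Pi^+$, with arc length $s$ measured from $\Sigma_k$. For $1\le k<d$ it passes through the midpoint of $\Sigma_k$. For $k=d$ it crosses $\Sigma_d$ at a distance $\varrho$ from $z_d$.

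\begin{lemma}\label{lem:normal}
The line $\gamma_k$ is complete. On it, $\delta\ge\max(|s|,\ell_k/2)$ for $k<d$ and $\delta\ge\max(|s|,\varrho)$ for $k=d$. Its end in $\Pi^\pm$ is a ray of direction $\varphi_k\pm(\pi/2+\pi k/h)$ on the cover.
\end{lemma}

\begin{proof}
The metric is complete and its cone angles exceed $2\pi$, so it is CAT(0). Call a straight ray from a point of $\mathcal L$ \emph{normal} if it makes angles at least $\pi/2$ with both directions of $\mathcal L$. The nearest-point projection to $\mathcal L$ sends a normal ray to its initial point and does not increase distances \cite[Chapter~II.2]{BH}. Since all zeros lie on $\mathcal L$, this proves the first two assertions.

The normal rays in $\Pi^+$ form a connected family, which includes a fan of angle $\pi/h+\chi_k$ at each $z_k$. Their direction in the coordinate $w$ varies continuously and equals $\varphi_k+\pi/2+\pi k/h$ over $\Sigma_k$. The limit of $\arg w$ along the ray also varies continuously, and it differs from the direction by a multiple of $2\pi$. This multiple is zero for rays starting far out on $\Sigma_0$, so it is always zero. The argument for $\Pi^-$ is the same.
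\end{proof}

\subsection{The normalized $T$-functions}

For $0\le k\le d$ we define entire functions $\tau_{a,k}$ by
\[
 \tau_{a,k}(\theta+i\varphi_k)
 =\exp\bigl[2\nu_a\bigl(\beta_ke^\theta+R^2\bar\beta_ke^{-\theta}\bigr)\bigr]\,T_{a,k}(\theta).
\]
They are continuous in $(\theta,R)$. We write $\mathbb S=\{|\im\theta|\le\pi/h\}$ and
\[
 \mathsf m_{a,k}(\theta)=m_a\ell_k(e^\theta+R^2e^{-\theta}),\qquad
 \hbar_*(\theta)=\min\bigl(e^{-\re\theta},\,e^{\re\theta}/R^2\bigr),
\]
with $\hbar_*=e^{-\re\theta}$ for $R=0$. Note that $R\hbar_*\le1$.

\begin{proposition}\label{prop:asymptotics}
One has $\tau_{a,0}=\tau_{a,d}=1$. There are constants $C,\delta_0>0$, independent of $R\ge0$, such that
\begin{equation}\label{eq:tau-estimate}
 |\tau_{a,k}(\theta)-1|\le C\hbar_*(\theta)
 \qquad\bigl(\theta\in\mathbb S,\ \hbar_*(\theta)\le\delta_0\bigr).
\end{equation}
For $1\le k<d$,
\begin{align}
 \tau_{a,k}(\theta+i\pi/h)\,\tau_{a,k}(\theta-i\pi/h)
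 &=\bigl(1+Y_{a,k}(\theta)\bigr)\prod_{b\sim a}\tau_{b,k}(\theta),\label{eq:tau-system}\\
 Y_{a,k}(\theta)\prod_{b\sim a}\tau_{b,k}(\theta)
 &=e^{-\mathsf m_{a,k}(\theta)}\,\tau_{a,k-1}(\theta-i\chi_k)\,\tau_{a,k+1}(\theta+i\chi_{k+1}).\label{eq:Y-tau}
\end{align}
\end{proposition}

\begin{proof}
Let $k\ge1$ and $|\im\theta+\varphi_k|\le\pi/h$, and put $\vartheta^\pm=\theta_a\mp i\pi k/h$. Then $T_{a,k}(\theta)$ is the pairing of the row $\Phi_a^*(\vartheta^-)$ with the column $\Phi_a(\vartheta^+)$. Let $\xi^\pm$ be the directions of the two ends of $\gamma_k$. Lemma~\ref{lem:normal} gives
\[
 \xi^++\im\vartheta^+=\im\theta+\varphi_k-\pi\epsilon_a/h\in J_a,
 \qquad \xi^-+\im\vartheta^-\in J_a-\pi .
\]
Thus the column is normalized at the end of $\gamma_k$ in $\Pi^+$, and the row at the end in $\Pi^-$.

Let $P$ and $S$ be formed from the coordinate $w_k$ and the parameter $\theta_a$. By \eqref{eq:wk}, on $\Pi^\pm$ we have $P_{\vartheta^\pm}=P$, and $S_{\vartheta^\pm}-S$ is the value of $S$ at $w_k=e^{\mp i\pi k/h}b_k^\pm$. These two points differ by $2i\beta_k$. Since $e^{\theta_a}\omega_a(D)=-i\nu_ae^\theta$, we obtain
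\[
 \omega_a(S_{\vartheta^+}-S)-\omega_a(S_{\vartheta^-}-S)
 =2\nu_a\bigl(\beta_ke^\theta+R^2\bar\beta_ke^{-\theta}\bigr).
\]
It follows that $\tau_{a,k}(\theta+i\varphi_k)$ is exactly the pairing of the row and the column that Lemma~\ref{lem:volterra} provides on $\gamma_k$ for the data $(P,S)$. Hence
\[
 |\tau_{a,k}(\theta+i\varphi_k)-1|\le\exp\Bigl(\int_{\gamma_k}|E|\Bigr)-1
\]
in either frame of Lemma~\ref{lem:gauge}, provided that \eqref{eq:error} applies on $\gamma_k$.

For $k<d$ we take $\delta_0=\min_k\ell_k/2$ and the frame with the smaller $|\hbar|$. Then \eqref{eq:error} and Lemma~\ref{lem:normal} give \eqref{eq:tau-estimate}. For $k=d$, letting $\varrho\to\infty$ gives $\tau_{a,d}=1$ on $\mathbb S$, and hence everywhere. The equality $\tau_{a,0}=1$ holds by definition.

The remaining identities follow from \eqref{eq:Tsystem} and the relations
\[
 \sum_{b\sim a}\nu_b=2\cos(\pi/h)\,\nu_a,\qquad
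 \beta_{k+1}+\beta_{k-1}-2\cos(\pi/h)\,\beta_k=Z_k\sin(\pi/h).\qedhere
\]
\end{proof}

\section{Absence of zeros and the TBA equations}\label{sec:TBA}

In this section we prove Theorem~\ref{thm:main}. By \eqref{eq:tau-estimate}, the strip contains no zeros when $R$ is large. As $R$ decreases, a zero could enter only through the boundary. There, \eqref{eq:tau-system} and \eqref{eq:Y-tau} express a product of $\tau$-functions as a sum of two terms evaluated inside the strip. We show that both terms stay in the right half-plane, so that their sum cannot vanish.

\subsection{The contraction}\label{sec:contraction}

Let $\mathsf s(\theta)=h/\bigl(4\pi\cosh(h\theta/2)\bigr)$. It has integral $1/2$ and Fourier transform $1/\bigl(2\cosh(\pi\xi/h)\bigr)$. Suppose that $\sigma$ is bounded and continuous on $\mathbb S$ and holomorphic inside. The residue theorem with the kernel $1/\sinh\frac h2(\theta'-\theta)$ gives
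\begin{equation}\label{eq:cauchy}
 \sigma=\mathsf s*F\quad(|\im\theta|<\pi/h),\qquad
 F(\theta):=\sigma(\theta+i\pi/h)+\sigma(\theta-i\pi/h).
\end{equation}

\begin{lemma}\label{lem:kernel}
For a bounded continuous function $L:\R\to\C^I$, the unique bounded solution of $\sigma=\mathsf s*(B\sigma+L)$ is $\sigma=K*L$. Moreover,
\[
 \lim_{\theta\to+\infty}e^\theta K_{ab}(\theta)=\nu_am_b/2\pi .
\]
\end{lemma}

\begin{proof}
Uniqueness holds because $B/2$ has norm $\cos(\pi/h)<1$. The eigenvalues of $B$ are $2\cos(\pi j/h)$, where $j$ runs over the exponents of $G$. On the corresponding eigenspace, $U_{n-1}$ acts by $\sin(\pi nj/h)/\sin(\pi j/h)$. In particular $U_{h-1}=0$.

With $y=\pi\xi/h$, the Fourier transform of \eqref{eq:kernel} is $\sum_nU_{n-1}\sinh((h-n)y)/\sinh(hy)$. Multiplication by $2\cosh y-B$ gives a telescoping sum equal to $1$. Hence $K=\mathsf s+\mathsf s*BK$, which proves the first assertion.

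The limit of $e^\theta K$ is $\pi^{-1}\sum_nU_{n-1}\sin(\pi n/h)$. By orthogonality of sines, this is $h/(2\pi\sin(\pi/h))$ times the projection $mm^{\mathsf T}/2h$ onto the Perron eigenvector.
\end{proof}

We consider families $F=(F_{a,k})$ of bounded continuous functions on $\R$, with $a\in I$ and $1\le k<d$, and put $F_{a,0}=F_{a,d}=0$. Define
\[
 (\mathcal AF)_{a,k}=\sum_{b\sim a}\mathsf s*F_{b,k},\qquad
 (\mathcal CF)_{a,k}(\theta)=(\mathsf s*F_{a,k-1})(\theta-i\chi_k)
   +(\mathsf s*F_{a,k+1})(\theta+i\chi_{k+1}),
\]
and, componentwise,
\begin{equation}\label{eq:Theta}
 \Theta(F)=\Log\bigl(e^{\mathcal AF}+e^{\mathcal CF-\mathsf m}\bigr).
\end{equation}
The weights $\mathsf v_{a,k}=m_a\sin(\pi k/d)$ define the norm $\|F\|=\max_{a,k}\sup|F_{a,k}|/\mathsf v_{a,k}$.

\begin{lemma}\label{lem:contraction}
There are positive numbers $\chi_*$, $A'<A$, and $\varkappa'<\varkappa$, depending only on $G$ and $d$, with $\varkappa\max\mathsf v\le\pi/3$ and the following property. If $\max|\chi_k|\le\chi_*$, then for all $R\ge0$ and all lengths $\ell_k$, the map $\Theta$ is a contraction from
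\[
 \mathcal B=\{\|\re F\|\le A,\ \|\im F\|\le\varkappa\}
 \quad\text{into}\quad
 \mathcal B'=\{\|\re F\|\le A',\ \|\im F\|\le\varkappa'\}.
\]
If all $\chi_k$ vanish, it is also a contraction on the space of all bounded real families.
\end{lemma}

\begin{proof}
Put $\lambda=\max(\cos(\pi/h),\cos(\pi/d))<1$, and let $\mathcal C_0$ be the operator $\mathcal C$ for $\chi=0$. The operators $\mathcal A$ and $\mathcal C_0$ are real, and their norms are at most $\lambda$ by the choice of weights. The number $\iota=\|\mathcal C-\mathcal C_0\|$ tends to zero with $\max|\chi_k|$, because $y\mapsto\mathsf s(\cdot+iy)$ is continuous in $L^1$.

Choose $\varkappa$ so that $\phi:=\varkappa\max\mathsf v$ satisfies $\phi\le\pi/3$ and $\cos\phi>\lambda$. Choose $A$ with $(1-\lambda)A>\log2/\min\mathsf v$. Then choose $\chi_*<\pi/h$ and an upper bound $\iota_*$ for the resulting values of $\iota$, so small that
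\[
 \varkappa':=\lambda\varkappa+\iota_*(A+\varkappa)<\varkappa,\qquad
 A':=\lambda A+\iota_*(A+\varkappa)+\frac{\log2}{\min\mathsf v}<A,\qquad
 \lambda+\iota_*<\cos\phi .
\]

Let $F\in\mathcal B$. The imaginary parts of $\mathcal AF$ and $\mathcal CF$ have norm at most $\varkappa'$. Both exponentials in \eqref{eq:Theta} therefore lie in the sector $|\arg|\le\phi$, and the argument of their sum lies between their arguments. This gives $\|\im\Theta(F)\|\le\varkappa'$. Since $\mathsf m\ge0$, the modulus of the sum lies between $\frac12|e^{\mathcal AF}|$ and $2\max(|e^{\mathcal AF}|,|e^{\mathcal CF}|)$. This gives $\|\re\Theta(F)\|\le A'$.

In this sector, the moduli of the two partial derivatives of $\Log(e^y+e^{y'})$ have sum at most $1/\cos\phi$. As $\mathcal B$ is convex, $\Theta$ has Lipschitz constant at most $(\lambda+\iota_*)/\cos\phi<1$ on it. For real families and $\chi=0$ the sum equals $1$, and the Lipschitz constant is at most $\lambda$.
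\end{proof}

\subsection{Continuation in the coupling}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $\max|\chi_k|\le\chi_*$. When $\tau_{a,k}$ has no zeros in $\mathbb S$, we write $\sigma_{a,k}$ for its logarithm that tends to zero as $\re\theta\to+\infty$. We define $F_{a,k}$ from $\sigma_{a,k}$ as in \eqref{eq:cauchy}. Call $R>0$ \emph{good} if no $\tau_{a,k}$ vanishes in $\mathbb S$ and $F\in\mathcal B$.

\emph{Good values satisfy a stronger bound.}
For $R>0$, estimate \eqref{eq:tau-estimate} shows that $\tau_{a,k}\to1$ at both ends of $\mathbb S$. If $R$ is good, then $\sigma$ is therefore bounded, and $\sigma=\mathsf s*F$. Equations \eqref{eq:tau-system} and \eqref{eq:Y-tau} become
\[
 e^F=e^{\mathcal AF}+e^{\mathcal CF-\mathsf m}.
\]
Since $|\im F_{a,k}|\le\pi/3$, this says that $F=\Theta(F)$. By Lemma~\ref{lem:contraction}, $F\in\mathcal B'$.

\emph{Every $R>0$ is good.}
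For large $R$ we have $\hbar_*\le1/R$ on all of $\mathbb S$, so $\sigma=O(1/R)$ and $R$ is good. The limits at the two ends of $\mathbb S$ are locally uniform in $R>0$. Hence $\tau_{a,k}$ depends continuously on $R>0$ in the supremum norm on $\mathbb S$. Near a value of $R$ without zeros, there are again no zeros, and $\sigma$ and $F$ vary continuously in that norm. Since $A'<A$ and $\varkappa'<\varkappa$, the set of good values is open.

Let good values $R_n$ tend to $R\ge0$. The functions $\sigma=\mathsf s*F$ for $R_n$ are uniformly bounded on compact subsets of the open strip. Thus the limit $\tau_{a,k}$ has no zeros there. For real $\theta$, the inequality
\[
 |\tau_{a,k}(\theta+i\pi/h)\,\tau_{a,k}(\theta-i\pi/h)|
 =e^{\re F_{a,k}(\theta)}\ge e^{-A\max\mathsf v}
\]
passes to the limit, so there are no zeros on the boundary either. If $R>0$, continuity of $F$ shows that $R$ is good. The set of good values is nonempty, open, and closed in $(0,\infty)$.

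\emph{The conformal limit.}
The preceding paragraph also proves (i) for $R=0$. Estimate \eqref{eq:tau-estimate} is uniform in $R$ as $\re\theta\to+\infty$. Hence $\sigma$ converges locally uniformly on $\mathbb S$ as $R\to0$, and $F$ converges pointwise within $\mathcal B'$. By dominated convergence, $\sigma=\mathsf s*F$ and $F=\Theta(F)$ remain true at $R=0$.

\emph{The integral equations.}
For every $R\ge0$, equation \eqref{eq:Y-tau} now gives
\begin{equation}\label{eq:logY}
 Y=\exp(\mathcal CF-\mathcal AF-\mathsf m).
\end{equation}
So $Y$ is bounded and $|\arg Y_{a,k}|\le2\pi/3$. We also have $1+Y=e^{F-\mathcal AF}$, and the exponent has imaginary part of modulus at most $2\pi/3$. Therefore $F=B\sigma+L$. Lemma~\ref{lem:kernel} gives
\begin{equation}\label{eq:sigma}
 \sigma_{a,k}=\sum_bK_{ab}*L_{b,k},
\end{equation}
first on $\R$ and then, by analytic continuation, in the open strip. Substitution in \eqref{eq:logY} gives \eqref{eq:TBA}. Since $\beta_1=0$, the case $k=1$ of \eqref{eq:sigma} is the formula for $T_{a,1}$. This proves (ii).

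The family $F$ is the unique fixed point of $\Theta$ in $\mathcal B$, so it is the limit of the iterates $\Theta^n(0)$. If $\chi=0$, these iterates are real, and $Y>0$. Conversely, any bounded positive continuous solution of \eqref{eq:TBA} gives a bounded real family $F=BK*L+L$. By Lemma~\ref{lem:kernel} it satisfies $\mathsf s*F=K*L$, and then \eqref{eq:TBA} gives $F=\Theta(F)$. This fixed point is unique, which proves (iii).

\emph{Arbitrary chains.}
For any chain and large $R$, estimate \eqref{eq:tau-estimate} gives (i) and $\sigma=O(1/R)$ on $\mathbb S$. Since $|\chi_k|<\pi/h$ and $\mathsf m_{a,k}\ge2m_a\ell_kR$, equation \eqref{eq:Y-tau} shows that $Y$ is uniformly small on $\R$. Then \eqref{eq:tau-system} gives $F=B\sigma+L$, and \eqref{eq:sigma} and \eqref{eq:TBA} follow as before.
\end{proof}

\begin{remark}
The Lie algebras of types $B_n$, $C_n$, $F_4$, and $G_2$ are the fixed algebras of pinned automorphisms of $D_{n+1}$, $A_{2n-1}$, $E_6$, and $D_4$. These automorphisms fix $f$ and $f_0$, and hence fix $u$ by uniqueness. Thus \eqref{eq:connection} is also the connection of the cyclic Higgs bundle of the fixed algebra. Theorem~\ref{thm:main} computes its Stokes data inside the simply-laced group.
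\end{remark}

\section{The regularized energy}\label{sec:energy}

In this section we fix $R>0$ and prove Theorem~\ref{thm:energy}. Both sides of the formula are expressed through the periods of one closed form. With $\mathcal V=\sum_{\widehat I}n_ae^{\alpha_a(x)}$, this form is
\[
 \eta=(\partial_wx,\partial_wx)\,dw+2R^2(\mathcal V-h)\,d\bar w .
\]
It is closed by \eqref{eq:toda-flat} and decays exponentially at infinity. A rotation of the flat coordinate multiplies $\eta$ by the inverse phase. We write $\eta_k$ for the form in the coordinate $w_k$.

\begin{lemma}\label{lem:bilinear}
The energy is
\[
 \mathcal E=\frac{\pi rd}{24}+\frac i4\sum_{k=1}^{d-1}Z_k\int_{\gamma_k}\eta_k .
\]
\end{lemma}

\begin{proof}
The lines $\gamma_1,\dots,\gamma_{d-1}$ project to distinct points of $\mathcal L$, so they are disjoint. They cut the plane into $d$ regions, each containing one zero. In each region we take $w$ to vanish at that zero. Then $w\eta$ is single-valued, and
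\[
 d(w\eta)=-4iR^2(\mathcal V-h)\,|p|^{2/h}d^2z .
\]
The integral of the right side over the plane is $-4i\mathcal E$.

Near the zero, $\partial_wx=-\rho\,(1+o(1))/((h+1)w)$. The integral of $w\eta$ over a small positively oriented circle therefore tends to
\[
 \frac{(\rho,\rho)}{(h+1)^2}\cdot\frac{2\pi i(h+1)}h=\frac{\pi ir}6,
\]
since $(\rho,\rho)=rh(h+1)/12$. Arcs at infinity do not contribute. On $\gamma_k$, the coordinates centered at $z_{k+1}$ and $z_k$ are $w_k+Z_k$ and $w_k$. The line $\gamma_k$ occurs with positive orientation in the boundary of the first region and with negative orientation in that of the second. Stokes' theorem gives
\[
 -4i\mathcal E=\sum_kZ_k\int_{\gamma_k}\eta_k-\frac{\pi ird}6 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:first-order}
As $\theta\to+\infty$ along the real axis,
\[
 \sigma_{a,k}(\theta)=\frac{i\nu_ae^{i\varphi_k}}{2h}\,e^{-\theta}\int_{\gamma_k}\eta_k+O(e^{-2\theta}).
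\]
\end{lemma}

\begin{proof}
We use the description of $\tau_{a,k}(\theta)$ as a pairing on $\gamma_k$ from the proof of Proposition~\ref{prop:asymptotics}. In the first frame of Lemma~\ref{lem:gauge}, the parameter is $\hbar=ie^{-\theta+i\varphi_k+i\pi\epsilon_a/h}$. We evaluate the pairing at the end in $\Pi^-$, where the row tends to $v_a^*$. Since $v_a^*W=v_a^*$, equation \eqref{eq:volterra} gives
\[
 \tau_{a,k}(\theta)=1+\int_{\gamma_k}v_a^*Ev_a+O(\hbar^2).
\]
Expanding the gauge transformation one order further gives $\Ad(g_0)E=\hbar E_1+O(\hbar^2\delta^{-2})$, where
\[
 E_1=dX-\tfrac12[\partial_wx,X]\,dw+R^2\bigl(\Ad(e^x)\Lambda^*-\Lambda^*\bigr)d\bar w .
\]
Only the orthogonal projection of $E_1$ to $\gh_\Lambda$ contributes to $v_a^*Ev_a$. The projection of $dX$ is zero.

The space $\g_1=\bigoplus_{\widehat I}\C e_b$ is an eigenspace of $\Ad(e^{2\pi i\rho/h})$. It contains $X$ and the remaining terms of $E_1$, and it meets $\gh_\Lambda$ in $\C\Lambda^*$. The projection of $\Xi\in\g_1$ is therefore $(\Xi,\Lambda)\Lambda^*/h$. Since
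\[
 ([\partial_wx,X],\Lambda)=-(\partial_wx,\partial_wx),\qquad
 (\Ad(e^x)\Lambda^*-\Lambda^*,\Lambda)=\mathcal V-h,
\]
the projection of $E_1$ is $\eta_k\Lambda^*/2h$. The lemma follows from $\omega_a(\overline D)=\nu_ae^{-i\pi\epsilon_a/h}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
The functions $L_{b,k}$ decay doubly exponentially, and $e^\theta K(\theta)$ is bounded. By \eqref{eq:sigma}, Lemma~\ref{lem:kernel}, and dominated convergence,
\[
 \lim_{\theta\to+\infty}e^\theta\sigma_{a,k}(\theta)
 =\frac{\nu_a}{2\pi}\sum_bm_b\int_\R e^\theta L_{b,k}(\theta)\,d\theta .
\]
Comparison with Lemma~\ref{lem:first-order} gives
\[
 iZ_k\int_{\gamma_k}\eta_k=\frac h\pi\sum_bm_b\ell_k\int_\R e^\theta L_{b,k}(\theta)\,d\theta .
\]
Substitution in Lemma~\ref{lem:bilinear} completes the proof.
\end{proof}

\begin{remark}
The limit $R\to0$ gives a check on the constants. By \eqref{eq:scaling} and \eqref{eq:decay}, $\mathcal E$ tends to the energy of the leading monomial of $p$. The proof of Lemma~\ref{lem:bilinear}, with one zero of order $d$, gives the value $\pi r(h+1)d^2/(24(h+d))$ for this energy. Theorem~\ref{thm:energy} then yields, at $R=0$,
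\[
 \frac6{\pi^2}\sum_{a,k}m_a\ell_k\int_\R e^\theta L_{a,k}(\theta)\,d\theta=\frac{rd(d-1)}{h+d}.
\]
This is the effective central charge usually obtained from dilogarithm identities \cite{KM,FK}. For $E_8$ and $d=2$ it equals $1/2$, the central charge of the Ising model.
\end{remark}

\end{document}
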